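\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb CP}
\newcommand{\Amin}{A_{\operatorname{min}}}
\newcommand{\cLag}{c_{\operatorname{Lag}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

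\begin{document}

\title[Monotonicity of extremal Lagrangian tori]{Monotonicity of extremal Lagrangian tori in ellipsoids and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D12; Secondary 53D45, 32S40}
\keywords{Capacities, extremal Lagrangian tori, monotone Lagrangian tori}

\begin{abstract}
A Lagrangian torus is extremal if the least positive area of a disc with boundary on it is as large as the ambient symplectic manifold permits. Extremal tori in a ball or an ellipsoid are known to lie in the boundary. We show that, in every dimension, they are exactly the \emph{monotone} tori contained in the boundary. It follows that every extremal torus in $\CP^n$ is monotone, as conjectured by K. Cieliebak and K. Mohnke, and that the same holds in every closed monotone toric manifold. We also show that a Lagrangian torus in the $2n$-dimensional unit disc is monotone as soon as its least positive area exceeds $\pi/(n+1)$, which is the optimal threshold.
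\end{abstract}

\maketitle

\section{Introduction and results}

We work in $\C^n$ with its standard symplectic form $\omega_0$, and in closed toric manifolds such as $\CP^n$. Lagrangian submanifolds are always closed and connected. For a Lagrangian $L\subset (X,\omega)$, K. Cieliebak and K. Mohnke \cite{CM} defined
\[
\Amin(L):=\inf\{\omega(A)\;:\;A\in\pi_2(X,L),\ \omega(A)>0\},
\]
and the capacity $\cLag(X,\omega)$ as the supremum of $\Amin$ over all Lagrangian tori in $X$. A torus which attains the supremum is called \emph{extremal}. A Lagrangian is \emph{monotone} if $\omega=\kappa\mu/2$ on $\pi_2(X,L)$ for some $\kappa>0$, where $\mu$ is the Maslov class. For $0<a_1,\dots,a_n<\infty$ we write
\[
E(a):=\Big\{z\in\C^n:\sum_i\frac{\pi|z_i|^2}{a_i}\le1\Big\},\qquad \Delta(a):=\Big(\sum_i\frac1{a_i}\Big)^{-1}.
\]
The closed unit disc is $D^{2n}=E(\pi,\dots,\pi)$, for which $\Delta=\pi/n$. The following is known.

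\begin{thm}[\cite{CM,DR,F1,FL}]\label{thm:known}
We have $\cLag(E(a))=\Delta(a)$, and every extremal torus in $E(a)$ lies in $\partial E(a)$.
\end{thm}

The capacity of $D^{2n}$ was found in \cite{CM}. The second assertion, conjectured for $D^{2n}$ by L. Lazzarini, was proved for $D^4$ by G. Dimitroglou Rizell \cite{DR} and for $D^{2n}$ by S. Faisal \cite{F1}. The case of a general ellipsoid is due to Faisal and Y. Li \cite{FL}, whose result covers all aspherical spin Lagrangians.

In $D^4$ it follows that there is just one extremal torus up to Hamiltonian isotopy \cite{DR}. In $D^{2n}$ with $n\ge3$ there are infinitely many \cite{F1}, and describing them leads, by symplectic reduction of the boundary, to the other conjecture on extremal tori recorded in \cite{CM} and \cite{DR}.

\begin{conj}[{\cite[Conjecture 1.8]{CM}}]\label{conj}
Every extremal Lagrangian torus in $\CP^n$ is monotone.
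\end{conj}

This is known for $\CP^2$, see \cite{F1,Bou}, and the analogue for $S^2\times S^2$ is in \cite{HK}. These proofs use four-dimensional methods. To our knowledge the conjecture has been open for every $n\ge3$; see the discussion in \cite{FL}.

Our main result turns the necessary condition of Theorem \ref{thm:known} into a characterisation.

\begin{thm}\label{thm:main}
Let $L\subset E(a)$ be a Lagrangian torus, or more generally an aspherical spin Lagrangian. Then $\Amin(L)\le\Delta(a)$, and equality holds if and only if $L$ is monotone and contained in $\partial E(a)$. In the case of equality, $\pi_1(L)$ contains $\Z^n$ as a subgroup of finite index.
\end{thm}

The new assertions are the monotonicity and the statement about $\pi_1(L)$. Our proof also recovers Theorem \ref{thm:known}, and does not use it.

\begin{cor}\label{cor:toric}
Conjecture \ref{conj} holds for all $n$. More generally, let $(M,\omega)$ be a closed symplectic toric manifold with $[\omega]=c_1(M)$. A Lagrangian torus in $M$ is extremal if and only if it is monotone. An aspherical spin Lagrangian $L\subset M$ has $\Amin(L)\le 1$, with equality if and only if it is monotone.
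\end{cor}

\begin{cor}\label{cor:disc}
Let $L\subset D^{2n}$ be a Lagrangian torus, $n\ge2$.
\begin{enumerate}
\item $L$ is extremal if and only if it is the preimage of a monotone Lagrangian under the Hopf map $S^{2n-1}\to\CP^{n-1}$.
\item If $\Amin(L)>\pi/(n+1)$, then $L$ is monotone. There is a non-monotone torus in $D^{2n}$ with $\Amin=\pi/(n+1)$.
\end{enumerate}
\end{cor}

For $n=2$, part (2) follows from the work of R. Hind and E. Opshtein \cite{HO}.

\begin{rem}
Asphericity cannot be omitted from Theorem \ref{thm:main}: for $n\ge3$ the Lagrangian $\{e^{i\theta}x:x\in\R^n,\ \|x\|=1\}\subset D^{2n}$ has $\Amin=\pi/2$. Nor can the ellipsoid be replaced by an arbitrary convex toric domain: the product of circles of areas $1$ and $2$ is extremal in the polydisc with these areas, and it is not monotone. The spin condition is only used to orient moduli spaces.
\end{rem}

The proof studies holomorphic discs whose area, regarded as a measure on the domain, has total mass $k$ and prescribed first $k$ moments. An inequality for the Fej\'er kernel prevents bubbling, so these discs can be counted by an ordinary mapping degree. When the moments vanish the problem has a circle symmetry, and localisation shows that the degree is a multinomial coefficient. When the moments approach those of $k$ unit point masses on the boundary, the solutions break into $k$ discs of least area and Maslov index two. This identifies certain coefficients of the powers of the generating polynomial $W$ of such discs. Finally, the monodromy theorem shows that a polynomial with these coefficients must involve $n$ independent variables, which forces $L$ to be monotone.

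Several ideas are borrowed. Producing many discs from one curve of bounded area is the strategy of \cite{CM}. Circle-equivariant methods for Lagrangian tori go back to C. Viterbo \cite{Vit}, and they are combined with asphericity in \cite{FL}. For tori already known to be monotone, D. Tonkonog \cite{Ton} proved by neck-stretching that the constant terms of the powers of $W$ are descendant Gromov--Witten invariants. In the toric case these are the ratios of factorials found by A. Givental \cite{Giv}. Proposition \ref{prop:product} is a formula of this kind which does not presuppose monotonicity. Bounding a number of variables by the size of a Jordan block is the method of A. Harder and J. Kramer-Miller \cite{HKM}. The passage from toric manifolds to ellipsoids is taken from \cite{F1,F2}.

\section{Preliminaries}\label{sec:prel}

For $b\in\R^n$ put $H_b(z):=\pi\sum_i b_i|z_i|^2$ and $e^{itb}:=\operatorname{diag}(e^{itb_1},\dots,e^{itb_n})$. For $d\in\Z^n$ put $\zeta^d:=\operatorname{diag}(\zeta^{d_1},\dots,\zeta^{d_n})$. For $L\subset\C^n$ we view the area $\omega$ and the Maslov class $\mu$ as homomorphisms on $\pi_1(L)=\pi_2(\C^n,L)$. The area is the integral of $\lambda_0=\frac12\sum_i(x_idy_i-y_idx_i)$. If $L$ is invariant under $\zeta^d$ for all $\zeta\in S^1$, then the orbit $\sigma_y(\zeta)=\zeta^dy$ of $y\in L$ satisfies
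\begin{equation}\label{eq:orbit}
\omega(\sigma_y)=H_d(y),\qquad \mu(\sigma_y)=2\sum_i d_i .
\end{equation}

After rescaling, every ellipsoid has the form $\{H_b\le1\}$ with $b_i>0$ and $\sum b_i=1$, and then $\Delta=1$. Let $T_b$ be the closure of the group $\{e^{itb}\}$. Its Lie algebra $\mathfrak t_b\subset\R^n$ contains $b$ and is spanned by integer vectors. A Lagrangian in $\{H_b=1\}$ is tangent to the characteristic foliation, and hence $T_b$-invariant. Dirichlet's approximation theorem, applied to the lattice $\mathfrak t_b\cap\Z^n$, gives vectors $d^{(l)}\in\mathfrak t_b\cap\Z^n$ with positive entries such that
\begin{equation}\label{eq:dirichlet}
k_l:=\sum_i d^{(l)}_i\to\infty,\qquad d^{(l)}-k_lb\to0 .
\end{equation}

Let $\DD\subset\C$ be the closed unit disc. Fix an open ball about the origin which contains $L$, and let $\cJ$ be the contractible space of $\omega_0$-compatible almost complex structures equal to $i$ outside it. By the maximum principle, a $J$-holomorphic disc with boundary in this ball stays in its closure. By Stokes' theorem there are no non-constant $J$-holomorphic spheres. We use the following standard results, as well as Gromov compactness for stable discs \cite{Fra} and a gluing theorem stated in Section \ref{sec:further}.

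\begin{enumerate}[leftmargin=*]
\item[(B)] \textbf{Bubbling} \cite[Chapter 4 and Appendix B]{MS}. Let $u_l$ be $J_l$-holomorphic maps on $\DD$, or on a half-disc, with uniformly bounded images and areas, where $J_l\to J$ in $\cJ$. Suppose that $u_l(x)\in g_l(x)L$ along the boundary (for a half-disc, along its diameter), where the $g_l$ are smoothly convergent paths of unitary matrices. Then a subsequence either converges in $C^\infty_{\rm loc}$, or develops a disc bubble at some boundary point $x$. In the second case every neighbourhood of $x$ carries area at least $\Amin(L)$ in the limit. (Passing to graphs turns the moving boundary conditions into totally real ones.)

\item[(D)] \textbf{Degree} \cite{ET,CMS}. A smooth Fredholm map of index zero with oriented determinant line has an integer degree over any point with compact preimage. The degree is invariant under homotopies of the map and the point for which the total preimage is compact, and it can be computed in a finite-dimensional reduction. A spin structure on the boundary condition of a Cauchy--Riemann operator on $\DD$ orients its determinant line, continuously in families \cite[Section 8.1]{FOOO}.

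\item[(L)] \textbf{Localisation} \cite{AB}. If $S^1$ acts on an oriented manifold $X$ and $\alpha$ is a closed equivariant form with compact support, then $\int_X\alpha=\int_{X^{S^1}}\alpha/e$, where $e$ is the equivariant Euler class of the normal bundle of the fixed set. A trivial bundle with weights $j_1,\dots,j_r$ has Euler class $\pm j_1\cdots j_r\hbar^r$, where $\hbar$ generates $H^2(BS^1)$.
\end{enumerate}

\section{The proofs of Corollaries \ref{cor:toric} and \ref{cor:disc}}

\begin{proof}[Proof of Corollary \ref{cor:toric}]
Since $[\omega]=c_1(M)$, the moment polytope can be written as $\{x:1+\langle x,v_i\rangle\ge0,\ i=1,\dots,N\}$, with $v_i$ the primitive inward normals. Delzant's construction presents $M$ as the quotient $\operatorname{pr}\colon Z\to M$ of
\[
Z=\{z\in\C^N:\ \text{for some $x$, }\ \pi|z_i|^2=1+\langle x,v_i\rangle\text{ for all }i\}
\]
by a free action of a torus with Lie algebra $\mathfrak g$, and $\operatorname{pr}^*\omega=\omega_0|_Z$. As the polytope is bounded, there are $b_i>0$ with $\sum b_iv_i=0$ and $\sum b_i=1$. Thus $Z\subset\{H_b=1\}$. Moreover $Z$ is simply connected, being a deformation retract of the complement of a union of coordinate subspaces of complex codimension at least two.

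For a Lagrangian $L\subset M$, the preimage $\widetilde L=\operatorname{pr}^{-1}(L)$ is Lagrangian in $\C^N$. Every disc in $(M,L)$ lifts to $(Z,\widetilde L)$, and every loop in $\widetilde L$ bounds a disc in $Z$. The projection preserves areas. It also preserves Maslov indices, because
\[
T\C^N|_Z\cong\operatorname{pr}^*TM\oplus(\mathfrak g\otimes\C),\qquad T\widetilde L\cong\operatorname{pr}^*TL\oplus\mathfrak g .
\]
So $L$ and $\widetilde L$ have the same set of pairs (area, Maslov index). In particular they have the same $\Amin$, and one is monotone if and only if the other is.

If $L$ is aspherical and spin, then so is the principal torus bundle $\widetilde L$. Theorem \ref{thm:main} now gives $\Amin(L)\le1$, with equality exactly when $L$ is monotone. The toric fibre over $x=0$ is a monotone torus, so $\cLag(M)=1$ and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
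(1) A Lagrangian in $S^{2n-1}$ is a union of Hopf fibres, so it is the preimage of a Lagrangian in $\CP^{n-1}$. By the previous proof, one of the two is monotone if and only if the other is. Now apply Theorem \ref{thm:main}.

(2) Put $A=\Amin(L)$, which is finite by Theorem \ref{thm:main}. The areas of discs on $L$ form a subgroup of $\R$, which must be $A\Z$. Since $(n+1)A>\pi$, the disc $D^{2n}$ embeds in the complement of a hyperplane in $\CP^n$, scaled so that a line has area $(n+1)A$. The group $\pi_2(\CP^n,L)$ is generated by $\pi_2(D^{2n},L)$ and the line. Hence $\Amin(L)=A$ also in $\CP^n$. By Corollary \ref{cor:toric}, $L$ is monotone in $\CP^n$, and therefore in $D^{2n}$.

For the last claim take the product of $n$ circles with areas $A,\dots,A,2A$, where $A=\pi/(n+1)$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}

Throughout this section $L\subset\C^n$ is an aspherical spin Lagrangian with
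\[
\Amin(L)\ge1 .
\]

\subsection{Discs with prescribed moments}\label{sec:moments}

Fix $d\in\Z^n$ with positive entries and put $k=\sum d_i$. Assume that
\begin{equation}\label{eq:hyp}
H_d\le k+\delta\ \text{ on }L,\qquad\text{for some }0\le\delta<1 .
\end{equation}
Let $\cB$ be the Banach manifold of maps $u\in W^{1,4}(\DD,\C^n)$ for which
\[
\ell_u(\zeta):=\zeta^{-d}u(\zeta),\qquad\zeta\in S^1,
\]
is a contractible loop in $L$. It is connected. Write $\ev(u)=u(1)\in L$. To $u\in\cB$ we attach the measure
\[
\nu_u:=u^*\omega_0+\big(k+\delta-H_d(u(e^{i\theta}))\big)\frac{d\theta}{2\pi}
\]
on $\DD$, whose second term is carried by the boundary circle. Along that circle $u^*\lambda_0=\ell_u^*\lambda_0+H_d(u)\,d\theta/2\pi$, and $\int\ell_u^*\lambda_0=0$ since $\ell_u$ is contractible in $L$. So $\nu_u$ has total mass $k+\delta$. If $u$ is $J$-holomorphic for some $J\in\cJ$, then $\nu_u$ is positive by \eqref{eq:hyp}.

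For a measure $\nu$ on $\DD$ let
\[
\Phi(\nu):=\Big(\int z\,d\nu,\ \int z^2d\nu,\ \dots,\ \int z^kd\nu\Big)\in\C^k,
\]
and put $\Phi(u):=\Phi(\nu_u)$. This is a smooth function on $\cB$. We write $\one=(1,\dots,1)\in\C^k$.

We test the moments against the harmonic extension of the normalised Fej\'er kernel,
\[
F(z):=\frac1{k+1}+\frac2{(k+1)^2}\sum_{j=1}^k(k+1-j)\operatorname{Re}z^j .
\]
On $S^1$ it equals $|q|^2$, where $q(z)=(1+z+\dots+z^k)/(k+1)$. As $|q|^2$ is subharmonic, $F\ge|q|^2$ on $\DD$. Also $F(1)=1$. The zeros of $F$ in $\DD$ are exactly the points
\[
\zeta_j:=e^{2\pi ij/(k+1)},\qquad j=1,\dots,k .
\]

\begin{lem}\label{lem:fejer}
Let $\nu$ be a positive measure on $\DD$ of mass $k+\delta$, with $\Phi(\nu)=-c\one$ for some $c\ge0$.
\begin{enumerate}
\item If $c<1-\delta$, then $\nu(\{\zeta\})<1$ for every $\zeta\in S^1$.
\item $\int F\,d\nu=(k+\delta-kc)/(k+1)$.
\item If $\delta=0$ and $c=1$, then $\nu$ is the sum of the unit masses at $\zeta_1,\dots,\zeta_k$.
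\end{enumerate}
\end{lem}

\begin{proof}
For $\zeta\in S^1$, integration term by term gives
\[
\nu(\{\zeta\})\le\int F(\bar\zeta z)\,d\nu(z)=\frac{k+\delta+c}{k+1}-cF(\zeta)\le\frac{k+\delta+c}{k+1}.
\]
This proves (1), and the case $\zeta=1$ gives (2). In case (3) we get $\int F\,d\nu=0$, so $\nu$ is carried by the $k$ points $\zeta_j$. Each has mass at most $1$ by the same inequality, and the total mass is $k$.
\end{proof}

For $J\in\cJ$ let $\dbar_Ju=\partial_xu+J(u)\partial_yu\in\cE:=L^4(\DD,\C^n)$, and put
\[
\cM(J,c):=\{u\in\cB:\ \dbar_Ju=0,\ \Phi(u)=-c\one\}.
\]

\begin{lem}\label{lem:compact}
The union of the spaces $\cM(J,c)$ over a compact family of pairs $(J,c)\in\cJ\times[0,1-\delta)$ is compact.
\end{lem}

\begin{proof}
The images are uniformly bounded and the areas are at most $k+\delta$. Given a sequence $u_l$, we may assume that $(J_l,c_l)\to(J,c)$ and that $\nu_{u_l}$ converges weakly to a measure $\nu$. This measure is positive, has mass $k+\delta$, and satisfies $\Phi(\nu)=-c\one$. A bubble would give it an atom of mass at least $1$ on $S^1$, contrary to Lemma \ref{lem:fejer}(1). By (B), a subsequence converges smoothly.
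\end{proof}

The linearised boundary condition $\zeta^dT_{\ell_u(\zeta)}L$ has Maslov index $2k$, so $\dbar_J$ has index $n+2k$. Hence
\[
\cF_J:=(\dbar_J,\Phi,\ev)\colon\cB\to\cE\times\C^k\times L
\]
has index zero. The spin structure of $L$ orients its determinant line. By Lemma \ref{lem:compact} and (D), the degree of $\cF_J$ over $(0,-c\one,p)$ is defined and is independent of $J\in\cJ$, $c\in[0,1-\delta)$ and $p\in L$. We denote it by $N(d)$. Since $\cB$ is connected, another orientation could only change the sign of $N(d)$.

\subsection{Computing the degree}

\begin{prop}\label{prop:degree}
Under the assumption \eqref{eq:hyp} we have
\[
N(d)=\pm\frac{k!}{d_1!\cdots d_n!}.
\]
\end{prop}

\begin{proof}
Take $J=i$ and $c=0$, and write $\dbar=\dbar_i$. Let $\lambda\in S^1$ act on $u\in\cB$ and $f\in\cE$ by
\[
(\lambda\cdot u)(z)=\lambda^{-d}u(\lambda z),\qquad(\lambda\cdot f)(z)=\bar\lambda\,\lambda^{-d}f(\lambda z).
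\]
Then $\dbar$ is equivariant, and the $j$-th component of $\Phi$ has weight $-j$. The compact set $\cM:=\cM(i,0)$ is invariant.

\emph{Step 1: the fixed points.} A holomorphic fixed point has the form $u_y(z)=z^dy$ with $y\in L$. Conversely, each $u_y$ lies in $\cM$, since its measure is invariant under rotation. So the fixed set $\cM^0\subset\cM$ is identified with $L$ by $\ev$.

An element of the kernel of the linearisation of $\dbar$ at $u_y$ is $z^d\xi(z)$, where $\xi$ is meromorphic, has boundary values in $T_yL$, and has as its only singularity a pole at $0$ of order at most $d_i$ in the $i$-th component. Let $\tau_y$ be the antilinear involution of $\C^n$ fixing $T_yL$. A holomorphic disc with boundary in $T_yL$ is constant, so the possible $\xi$ are exactly
\[
\xi(z)=v+P(1/z)+\tau_yP(\bar z),
\]
where $v\in T_yL$ and $P$ is a $\C^n$-valued polynomial with $P(0)=0$ and $\deg P_i\le d_i$. The kernel thus has dimension $n+2k$, and the linearisation is onto. The circle acts by $\xi(z)\mapsto\xi(\lambda z)$. Therefore the kernels form the equivariant bundle $TL\oplus K$ over $\cM^0$, where the coefficients of $P$ trivialise $K$, with weights $-1,\dots,-d_i$ for $i=1,\dots,n$.

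\emph{Step 2: reduction to finite dimensions.} The monomials in $z,\bar z$ times the coordinate vectors are weight vectors, and they span a dense subspace of $\cE$. Since $\cM$ is compact, finitely many of them span a complex subspace $V$ to which $\dbar$ is transverse on an invariant neighbourhood of $\cM$. In this neighbourhood, $X:=\dbar^{-1}(V)$ is an oriented manifold of dimension $n+2k+\dim_\R V$. The circle acts on it continuously and by diffeomorphisms, hence smoothly \cite{Mon}. The map
\[
s:=(\dbar,\Phi)\colon X\to V\oplus\C^k
\]
is equivariant and has zero set $\cM$. Shrink $X$ to a relatively compact invariant neighbourhood of $\cM$. Let $\Theta$ be an equivariant Thom form of $V\oplus\C^k$ supported so near $0$ that $s^*\Theta$ has compact support. Let $\eta\in H^n(L;\R)$ have integral $1$. By (D), $N(d)$ is the degree of $(s,\ev)$, that is, the integral over $X$ of the product of $\ev^*\eta$ with the ordinary form underlying $s^*\Theta$.

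\emph{Step 3: the class $\ev^*\eta$ extends equivariantly.} For a component $X_0$ of $X$, the fundamental group of the Borel construction $X_0\times_{S^1}ES^1$ is the quotient of $\pi_1(X_0)$ by the class of an orbit. The map $\ev$ takes the orbit of $u$ to the loop $\ell_u$, which is contractible. So $\ev_*$ factors through this quotient. Since $L$ is aspherical, $\ev$ extends up to homotopy to a map $X_0\times_{S^1}ES^1\to L$. Pulling back $\eta$ gives a class $\tilde\eta\in H^n_{S^1}(X;\R)$ extending $\ev^*\eta$. Thus $N(d)=\int_Xs^*\Theta\wedge\tilde\eta$.

\emph{Step 4: localisation.} Write $V=V^0\oplus V'$, where $V^0$ is the fixed subspace. On $X^{S^1}$ the map $s$ takes values in $V^0$, and by Step 1 it cuts out $\cM^0$ transversely. The restriction of $\Theta$ to $V^0$ represents the Thom class of $V^0$ times $e(V')e(\C^k)$. Along $\cM^0$ the normal bundle of $X^{S^1}$ is the trivial equivariant bundle $K\oplus V'$. Since $\cM^0$ is connected, (L) gives
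\[
N(d)=\pm\frac{e(V')\,e(\C^k)}{e(V')\,e(K)}\int_{\cM^0}\tilde\eta=\pm\frac{k!}{d_1!\cdots d_n!}.\qedhere
\]
\end{proof}

\subsection{The Lagrangian lies in the boundary}

The non-vanishing of the degree already reproves Theorem \ref{thm:known}.

\begin{prop}\label{prop:boundary}
Let $b_i>0$ and $\sum b_i=1$. If $H_b\le1$ on $L$, then $H_b=1$ on $L$.
\end{prop}

\begin{proof}
Fix $p\in L$. Take $d=d^{(l)}$ and $k=k_l$ from \eqref{eq:dirichlet}, and put $\delta=\max_L|H_{d-kb}|$. Then $\delta\to0$ as $l\to\infty$. Since $H_d=kH_b+H_{d-kb}$, the assumption \eqref{eq:hyp} holds for large $l$. Put $c=1-\delta-1/k$. By Proposition \ref{prop:degree} there is $u\in\cM(i,c)$ with $u(1)=p$, and Lemma \ref{lem:fejer}(2) gives
\[
\int F\,d\nu_u=\delta+\frac1{k+1}\longrightarrow0 .
\]

Define $v_l(w)=u(e^{iw/k})$ on the half-disc $\{|w|\le\frac12,\ \operatorname{Im}w\ge0\}$. For $z=e^{iw/k}$ and $0\le j\le k$ we have $|z^j-1|\le e^{1/2}-1<\frac23$, so $F(z)\ge|q(z)|^2\ge\frac19$. The $\nu_u$-measure of this region therefore tends to zero. This means that the area of $v_l$ tends to zero, and that
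\begin{equation}\label{eq:small}
\int_{-1/2}^{1/2}\frac{k+\delta-H_d(v_l(x))}{k}\,dx\longrightarrow0,
\end{equation}
where the integrand is non-negative.

The boundary condition is $v_l(x)\in e^{ixd/k}L$, and $d/k\to b$. By (B), a subsequence of $v_l$ converges locally uniformly to a holomorphic map of area zero. This map is the constant $p$, because $v_l(0)=p$. The integrand in \eqref{eq:small} then converges locally uniformly to $1-H_b(p)$, which must vanish.
\end{proof}

\subsection{Breaking the solutions into discs of least area}\label{sec:further}

From now on assume that $\Amin(L)=1$, so that all areas are integers.

By L. Lazzarini's decomposition theorem \cite{Laz}, the class of a non-constant $J$-holomorphic disc is a sum of classes of simple discs, and there are at least two summands, counted with multiplicity, unless the disc is itself simple. So discs of area $1$ are simple, and we can fix $J\in\cJ$ for which they are all regular. They cannot bubble. Those of Maslov index $\mu$, with one boundary marked point and taken up to reparametrisation, thus form a closed oriented manifold $\cN_\mu$ of dimension $n+\mu-2$.

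Fix a regular value $p\in L$ of all the evaluation maps $\cN_\mu\to L$, and put $\Gamma=\pi_1(L,p)$. No disc of area $1$ with $\mu<2$ passes through $p$. Finitely many $w\in\cN_2$ evaluate to $p$. Each has a sign $\varepsilon(w)$, the local degree of the evaluation map, and a based boundary class $[\partial w]\in\Gamma$. Define
\[
W:=\sum_w\varepsilon(w)\,[\partial w]\in\Z[\Gamma].
\]
Every $\gamma$ in the support of $W$ satisfies
\begin{equation}\label{eq:support}
\omega(\gamma)=1,\qquad\mu(\gamma)=2 .
\end{equation}

\begin{prop}\label{prop:product}
Let $d\in\Z^n$ have positive entries with sum $k$. Suppose that $L$ is invariant under $\zeta^d$ for all $\zeta\in S^1$, and that $H_d=k$ on $L$. Let $\sigma\in\Gamma$ be the class of the orbit $\zeta\mapsto\zeta^dp$. Then the coefficient of $\sigma$ in $W^k$ is $\pm k!/(d_1!\cdots d_n!)$.
\end{prop}

\begin{proof}
We take $\delta=0$ in Section \ref{sec:moments} and compute $N(d)$ using our fixed $J$ and $p$, with $c$ close to $1$. Now $\nu_u=u^*\omega_0$. The map $(\zeta,\zeta')\mapsto\zeta'^{\,d}\ell_u(\zeta)$ of a two-torus shows that $[\partial u]=[\ell_u]\sigma$ when $u(1)=p$. So the elements of $\ev^{-1}(p)\subset\cB$ are the discs with boundary on $L$ in the based class $\sigma$. We orient their moduli space in the usual way, by the spin structure of $L$.

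\emph{Step 1: the limit configurations.} Let $\overline\cM$ be the compact space of stable $J$-holomorphic discs in the class $\sigma$, with one interior marked point and one boundary marked point mapped to $p$. The component containing the interior point is called the main component. We identify it with $\DD$ so that the interior point is $0$, and so that the boundary marked point, or the node leading to it, is $1$.

For $u\in\overline\cM$ let $\nu_u$ be the area measure of the main component, plus an atom at each of its nodes whose mass is the area of the tree attached there. This positive measure of mass $k$ depends weakly continuously on $u$, since no area is lost under Gromov convergence. Hence $\Phi$ extends continuously to $\overline\cM$.

Suppose that $\Phi(u)=-\one$. By Lemma \ref{lem:fejer}(3), the main component is constant, and the only trees attached to it are at $\zeta_1,\dots,\zeta_k$, each of area $1$. In particular the boundary marked point lies on the main component, whose value is therefore $p$. Each tree is a single disc $w_j$ of area $1$, with its node mapped to $p$. We have $\mu(w_j)\ge2$ by the choice of $p$, and $\sum_j\mu(w_j)=\mu(\sigma)=2k$ by \eqref{eq:orbit}. So every $w_j$ has Maslov index two. Conversely, all such configurations satisfy $\Phi=-\one$. Thus $\Phi^{-1}(-\one)$ is the finite set of tuples
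\[
x=(w_1,\dots,w_k),\qquad[\partial w_1]\cdots[\partial w_k]=\sigma,
\]
of discs counted by $W$.

\emph{Step 2: gluing.} Fix such an $x$. On each $w_j$ choose an interior immersed point, and a small submanifold $S_j\subset\C^n$ of codimension two transverse to $w_j$ at that point. An element of $\overline\cM$ near $x$ has a unique nearby point of its domain which is mapped to $S_j$. Let $a_j\in\DD$ be this point if it lies on the main component, and otherwise the position of the node of the $j$-th bubble. Then $a=(a_1,\dots,a_k)$ is a coordinate on the moduli space of the stabilised domains, equal to $a^0:=(\zeta_1,\dots,\zeta_k)$ at $x$.

The linearised problem at $x$, with fixed domain and with the constraints at $p$ and the $S_j$, is invertible. Indeed, the constant disc is regular, and its kernel $T_pL$ is removed by the constraint at $p$. Each $w_j$ is regular and a regular point of the evaluation map. With its node kept at $p$, its kernel consists of the infinitesimal reparametrisations fixing the node, and these are removed by $S_j$.

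The gluing theorem for regular stable discs (\cite[Section 7.1]{FOOO}, \cite{FOOO2}) and its compatibility with orientations \cite[Section 8.3]{FOOO} therefore give the following.
\begin{enumerate}[leftmargin=*]
\item[(G)] The map $a$ is a homeomorphism from a neighbourhood of $x$ in $\overline\cM$ onto a neighbourhood of $a^0$ in $\DD^k$. Where all $|a_j|<1$, the solutions are regular and $a$ is a diffeomorphism of sign $\varepsilon_0\prod_j\varepsilon(w_j)$. Here $\varepsilon_0=\pm1$ depends only on $n$ and $k$.
\end{enumerate}
Write $u(a)$ for the inverse map, and restrict it to
\[
Q:=\{a\in\DD^k:\ |a_j-\zeta_j|\le\rho\text{ for all }j\}.
\]
We choose $\rho$ so small that the ranges of the different $a_j$ are disjoint, and that the sets $u(Q)$ belonging to different $x$ are disjoint.

\emph{Step 3: the local degree.} We claim that $a\mapsto\Phi(u(a))$ has degree $1$ on $Q$ over $-c\one$, for all $c<1$ close enough to $1$. Consider the positive measures of mass $k$
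\[
\nu_{t,a}:=(1-t)\,\nu_{u(a)}+t\sum_j(\text{unit mass at }a_j),\qquad t\in[0,1].
\]
We check that $\Phi(\nu_{t,a})\ne-c\one$ for $a\in\partial Q$.

If $|a_j|=1$ for some $j$, then $u(a)$ has a bubble of area $1$ at $a_j$. So $\nu_{t,a}(\{a_j\})\ge1$, and Lemma \ref{lem:fejer}(1) applies.

On the rest of $\partial Q$ we have $|a_j-\zeta_j|=\rho$ for some $j$. By compactness it is enough to show that $\Phi(\nu_{t,a})\ne-\one$ there. If equality held, $\nu_{t,a}$ would be carried by the $\zeta_j$, by Lemma \ref{lem:fejer}(3). For $t>0$ this forces $a=a^0$. For $t=0$ it forces $u(a)=x$, and again $a=a^0$. Both are impossible.

So we may compute the degree at $t=1$, where the map is given by the power sums $a\mapsto(\sum_ja_j^m)_{m=1}^k$. This map is holomorphic and injective on $Q$, and has invertible derivative. By Newton's identities, the power sums all equal $-c$ exactly when
\[
\prod_{j=1}^k(1-a_jz)=\sum_{m=0}^k\frac{c(c+1)\cdots(c+m-1)}{m!}\,z^m ,
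\]
the right-hand side being the truncation of $(1-z)^{-c}$. For $0<c<1$ its coefficients are positive and strictly decreasing. By the Enestr\"om--Kakeya theorem it has no zeros in $\DD$, so all $|a_j|<1$. As $c\to1$ the $a_j$, suitably ordered, tend to the $\zeta_j$. Hence there is exactly one solution in the interior of $Q$, and the claim follows.

\emph{Step 4.} Since $\overline\cM$ is compact, for $c$ close to $1$ all of $\Phi^{-1}(-c\one)$ lies in the union of the sets $u(Q)$. By (G) and Step 3,
\[
N(d)=\pm\sum_x\prod_j\varepsilon(w_j).
\]
The sum is the coefficient of $\sigma$ in $W^k$. Proposition \ref{prop:degree} completes the proof.
\end{proof}

The next lemma is only needed when $L$ is not a torus.

\begin{lem}\label{lem:abelian}
The subgroup $G\subset\Gamma$ generated by the support of $W$ is free abelian of finite rank.
\end{lem}

\begin{proof}
Let $\widehat L\to L$ be the covering whose fibre over $y$ is $\pi_1(L,y)$. Taking boundary classes lifts the evaluation map to a map $\cN_2\to\widehat L$. The coefficient of $\gamma$ in $W$ is the degree of this map over the point $\gamma\in\widehat L$. As $\cN_2$ is closed, this degree is constant on each component of $\widehat L$. So the coefficients of $W$ are constant on conjugacy classes.

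The support of $W$ is finite, so each of its elements has a centraliser of finite index. Hence the centre of $G$ has finite index in $G$, and by Schur's theorem $[G,G]$ is finite. The fundamental group of an aspherical manifold is torsion-free. So $G$ is abelian, torsion-free and finitely generated.
\end{proof}

\subsection{A lower bound on the number of variables}

The following statement is purely algebraic; compare \cite{HKM}.

\begin{prop}\label{prop:rank}
Let $d_1,\dots,d_n$ be positive integers with sum $k$. Let $f$ be a Laurent polynomial in $r$ variables. Suppose that for every $m\ge1$ the constant term of $f^m$ equals, up to a sign which may depend on $m$,
\[
B_m:=\frac{(mk)!}{(md_1)!\cdots(md_n)!}.
\]
Then $r\ge n-1$.
\end{prop}

\begin{proof}
We may assume $n\ge2$. The Laurent polynomial $g(x,x')=f(x)f(x')$ has $R=2r$ variables, and the constant term of $g^m$ is $B_m^2$. We study the monodromy of $h(t):=\sum_{m\ge0}B_m^2t^m$ in two ways.

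\emph{The hypergeometric equation.} Write $(\alpha)_m=\alpha(\alpha+1)\cdots(\alpha+m-1)$. We have $(mk)!=k^{mk}\prod_{j=1}^k(j/k)_m$, and similarly for $(md_i)!$. After cancelling common factors we obtain
\[
B_m^2=C^m\,\frac{(\alpha_1)_m\cdots(\alpha_N)_m}{(\beta_1)_m\cdots(\beta_N)_m},
\]
where $C>0$, all parameters lie in $(0,1]$, no $\alpha_i$ equals a $\beta_j$, and exactly $e:=2n-2$ of the $\beta_j$ equal $1$. With $\vartheta=t\,d/dt$, the series $h$ is annihilated by
\[
\prod_j(\vartheta+\beta_j-1)-Ct\prod_i(\vartheta+\alpha_i).
\]
No difference $\alpha_i-\beta_j$ is an integer. So the monodromy representation of this operator on its solution space $S$ is irreducible \cite[Propositions 3.2 and 3.3]{BH}. In particular, the analytic continuations of $h$ span $S$.

Applied to the series
\[
\sum_{m\ge0}C^m\,\frac{\prod_i(\alpha_i+s)_m}{\prod_j(\beta_j+s)_m}\,t^{m+s},
\]
the operator gives $t^s\prod_j(s+\beta_j-1)$, which vanishes to order $e$ at $s=0$. Differentiating $e-1$ times at $s=0$ yields a solution of the form $h(t)(\log t)^{e-1}$ plus lower powers of $\log t$ with holomorphic coefficients. Therefore the monodromy of $S$ around $t=0$ has a Jordan block of size at least $e$.

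\emph{The period integral.} Put $U_t=\{x\in(\C^*)^R:tg(x)\ne1\}$. For small $t$,
\[
h(t)=\frac1{(2\pi i)^R}\int_{(S^1)^R}\frac1{1-tg(x)}\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_R}{x_R}.
\]
By resolution of singularities and generic smoothness, over the complement $\Sigma$ of a finite set in $\C^*\setminus\{1/C\}$ the family $U_t$ has a smooth projective compactification whose boundary is a relative simple normal crossing divisor. The groups $H_R(U_t;\C)$ form a local system on $\Sigma$. Integration of the above form maps this local system to germs of holomorphic functions of $t$, and takes monodromy to analytic continuation. Its image contains $h$. So $S$ is a subquotient of $H_R(U_t;\C)$, and the dual $S^*$ is an irreducible subquotient of $H^R(U_t;\C)$.

Let $Y_t^{(j)}$ be the disjoint union of the $j$-fold intersections of boundary components, with $Y_t^{(0)}$ the compactification itself. These are smooth projective families over $\Sigma$. There is a spectral sequence of local systems $H^i(Y_t^{(j)})\Rightarrow H^{i+j}(U_t)$ \cite[Section 3.2]{Del}. Hence $S^*$ is a subquotient of some $H^i(Y_t^{(j)})$ with $i\le R$. The monodromy theorem \cite[Theorem 14.1]{Katz} states that a local monodromy $T$ on the $i$-th cohomology of a smooth projective family over a curve satisfies $(T^l-1)^{i+1}=0$ for some $l\ge1$. So the Jordan blocks of the monodromy of $S$ around $0$ have size at most $R+1$.

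Together these give $2n-2\le2r+1$, and hence $r\ge n-1$.
\end{proof}

\subsection{Monotonicity, and the end of the proof}

Write the ellipsoid as $\{H_b\le1\}$ with $\sum b_i=1$, so that $\Delta=1$. Let $L$ be an aspherical spin Lagrangian contained in it.

\emph{The inequality.} If $\Amin(L)>1$, then a slightly smaller dilate of $L$ lies in $\{H_b<1\}$ and still has $\Amin\ge1$. This contradicts Proposition \ref{prop:boundary}.

\emph{Equality implies monotonicity.} Suppose that $\Amin(L)=1$. By Proposition \ref{prop:boundary} we have $L\subset\{H_b=1\}$, so $L$ is $T_b$-invariant. Take $d=d^{(l)}$ and $k=k_l$ from \eqref{eq:dirichlet}, with $l$ so large that $|H_d-k|=|H_{d-kb}|<1$ on $L$. By \eqref{eq:orbit}, the values of $H_d$ on $L$ are areas of discs, hence integers. So $H_d=k$ on $L$.

Let $\sigma\in\Gamma$ be the orbit class of $d$. The element $W$ does not depend on $d$, so we may apply Proposition \ref{prop:product} to every multiple $md$. The coefficient of $\sigma^m$ in $W^{mk}$ is thus $\pm B_m$, for all $m\ge1$.

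In particular $\sigma$ belongs to the free abelian group $G$ of Lemma \ref{lem:abelian}. Let $r$ be the rank of $G$. Then $G_0:=G\cap\ker\omega$ has rank $r-1$. By \eqref{eq:support} and $\omega(\sigma)=k$, the element
\[
f:=\sigma^{-1}W^k
\]
lies in $\Z[G_0]$. It is therefore a Laurent polynomial in $r-1$ variables, and the constant term of $f^m$ is $\pm B_m$. Proposition \ref{prop:rank} gives $r\ge n$.

The covering of $L$ corresponding to $G$ is a connected aspherical $n$-manifold with fundamental group $\Z^r$, so its $r$-th homology group is non-zero. Hence $r=n$ and the covering space is compact. Thus $G\cong\Z^n$ has finite index in $\Gamma$. By \eqref{eq:support}, the homomorphism $\omega-\mu/2\colon\Gamma\to\R$ vanishes on $G$. It therefore vanishes on all of $\Gamma$, and $L$ is monotone.

\emph{The converse.} Suppose that $L\subset\{H_b=1\}$ and that $\omega=\kappa\mu/2$. By \eqref{eq:orbit} we have $H_d=\kappa\sum_id_i$ on $L$ for every $d\in\mathfrak t_b\cap\Z^n$. By linearity the same holds with $b$ in place of $d$, so $\kappa=1$. Since $L$ is orientable, $\mu$ is even and all areas are integers. Thus $\Amin(L)\ge1$, and equality holds by the first part. This proves Theorem \ref{thm:main}. \qed

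\begin{thebibliography}{99}

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem{Bou} K. Boustany, \emph{Packing integral tori in del Pezzo surfaces}; Theorem 4.5, as quoted in \cite{F2}.

\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018), 213--295.

\bibitem{CMS} K. Cieliebak, I. Mundet i Riera and D. Salamon, \emph{Equivariant moduli problems, branched manifolds, and the Euler class}, Topology 42 (2003), 641--700.

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{DR} G. Dimitroglou Rizell, \emph{Uniqueness of extremal Lagrangian tori in the four-dimensional disc}, arXiv:1512.00039.

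\bibitem{ET} K. D. Elworthy and A. J. Tromba, \emph{Degree theory on Banach manifolds}, Proc. Sympos. Pure Math. 18, Part 1, Amer. Math. Soc., 1970, 86--94.

\bibitem{F1} S. Faisal, \emph{Extremal Lagrangian tori in toric domains}, arXiv:2504.13076.

\bibitem{F2} S. Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

\bibitem{FL} S. Faisal and Y. Li, \emph{Lagrangian capacity and chain level string topology}, arXiv:2606.20051.

\bibitem{Fra} U. Frauenfelder, \emph{Gromov convergence of pseudoholomorphic disks}, J. Fixed Point Theory Appl. 3 (2008), 215--271.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Exponential decay estimates and smoothness of the moduli space of pseudoholomorphic curves}, Mem. Amer. Math. Soc. (2024).

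\bibitem{Giv} A. Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998, 141--175.

\bibitem{HKM} A. Harder and J. Kramer-Miller, \emph{The diagonal and Hadamard grade of hypergeometric functions}, arXiv:2504.10354.

\bibitem{HK} R. Hind and E. Kerman, \emph{Packing Lagrangian tori}, Geom. Topol. 28 (2024).

\bibitem{HO} R. Hind and E. Opshtein, \emph{Squeezing Lagrangian tori in dimension 4}, Comment. Math. Helv. 95 (2020), 535--567.

\bibitem{Katz} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{Laz} L. Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011), 213--256.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

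\bibitem{Mon} D. Montgomery, \emph{Topological groups of differentiable transformations}, Ann. of Math. 46 (1945), 382--387.

\bibitem{Ton} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem{Vit} C. Viterbo, \emph{A new obstruction to embedding Lagrangian tori}, Invent. Math. 100 (1990), 301--320.

\end{thebibliography}

\end{document}
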